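# Strange attractors in the steadily forced Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the incompressible Navier–Stokes equations in dimension two or three, on a flat torus or on a smooth bounded domain with no-slip boundary condition. We prove that every smooth flow on a closed manifold occurs, up to an arbitrarily small perturbation and a rescaling of time, on an exponentially attracting invariant manifold. The force is smooth, independent of time, and supported in any prescribed open set. In particular, there are hyperbolic strange attractors for a nonempty open set of steady forces.

## 1. Introduction

Let $d\in\{2,3\}$ and consider

$$\partial_tu+(u\cdot\nabla)u+\nabla p=\nu\Delta u+f(x),\qquad \operatorname{div}u=0\quad\text{in }\Omega. \tag{1}$$

Either $\Omega\subset\mathbb R^d$ is a bounded domain with smooth boundary and $u|_{\partial\Omega}=0$, or $\Omega$ is a flat torus and $u,f$ have zero mean. Let $H\subset L^2$ and $V\subset H^1$ be the usual spaces of divergence-free fields. Strong solutions define a local semiflow on $V$.

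Ruelle and Takens [RT] proposed in 1971 that steadily forced viscous fluids have strange attractors. Proving that (1) has one is a long-standing problem; see Yudovich's list [Y].

### Previous results

The strongest results I know are the following.

- Cadiot [Ca] gave a computer-assisted proof of a transverse homoclinic orbit, and hence of positive entropy, for (1) on $\mathbb T^2$ with $f=\sin(4x_2)e_1$ and $\nu=0.038$. He also lifted it to higher-dimensional tori. His chaotic sets are horseshoes in a symmetry class. They are of saddle type, not attractors.
- Vakulenko [V1, V2] realized all hyperbolic dynamics in two-dimensional Marangoni and Boussinesq convection. These constructions rely on an additional scalar field coupled to the fluid.
- Torres de Lizaur [TL] embedded chaotic flows in the Euler equations on specially constructed manifolds of high dimension.

### New results

Fix a smooth vector field $X$ on a closed manifold $M$, an integer $r\ge1$, and $\delta>0$. A local semiflow $S_t$ on a Hilbert space **realizes $X$** if there is a $C^{r+1}$ embedding $h$ of $M$ into that space with the following properties.

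1. There are $\theta>0$ and a vector field $X'$ with $\|X'-X\|_{C^r}<\delta$ whose flow $X'_t$ satisfies $S_t\circ h=h\circ X'_{\theta t}$.
2. There are $C,c>0$ such that every $u$ in a neighbourhood of $h(M)$ has a global forward orbit and, for some $m\in M$,
$$\|S_tu-S_th(m)\|\le Ce^{-ct}\operatorname{dist}(u,h(M))\qquad(t\ge0).$$

**Theorem 1.** *For every $\Omega$ as above, every $\nu>0$, every nonempty open set $\mathcal O\subset\Omega$, and all $(M,X,r,\delta)$, there is $f\in C_c^\infty(\mathcal O;\mathbb R^d)$ such that the semiflow of (1) on $V$ realizes $X$. The same holds for all forces in an $L^2$ neighbourhood of $f$.*

**Corollary 2.** *For every $\Omega$ and $\nu$, each of the following occurs, for a nonempty open set of steady forces, as a compact asymptotically stable invariant set of (1) in $V$:*

- *a hyperbolic attractor orbit equivalent to a suspended Smale–Williams solenoid, which is transitive and has positive entropy and an SRB measure;*
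- *a geometric Lorenz attractor;*
- *any prescribed Anosov flow, up to orbit equivalence.*

*In particular, (1) has transitive attractors of arbitrarily large dimension with arbitrarily many positive Lyapunov exponents.*

*Proof.* These attractors occur on closed manifolds and persist, with the stated properties, under $C^r$-small perturbations for large $r$ [KH, BR, GW]. Property 2 transfers asymptotic stability from $M$ to $V$. For the last assertion, use geodesic flows of closed hyperbolic manifolds. ∎

No symmetry is imposed, and the proof uses no computer. The force depends on $X$ and is not explicit, and the attractors are local. I claim nothing about a prescribed force, such as the one in [Ca].

### Method

Baldomá, Ibáñez and Seara [BIS] obtain chaos from conditions at a single degenerate equilibrium, a Hopf-zero singularity (see also [IR]). They blow up its unfolding, giving size $\varepsilon$ to the state and the linear parameter, and size $\varepsilon^2$ to the constant parameter. We use the same principle and the same blow-up. In their setting the chaos comes from exponentially small terms. We construct steady flows so degenerate that it appears at leading order.

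The finite-dimensional reductions in Section 3 follow the realization method of Poláčik [P], as developed for quadratic systems in [V1, V2].

The main work is to construct the steady flow. We show that the linearized Navier–Stokes operators have a very large closure. This uses the anisotropic kinetic alpha effect [FSS], Taylor dispersion [T], and the idea that stiff fibres produce nonlocal limits [CS]. We find the singularity in the closure, and then transfer it back by a stable-multiplicity argument in the spirit of [CdV].

## 2. The singularity

After shrinking $\mathcal O$, translating and rescaling, assume that $\nu=1$ and that $\mathcal O=(-2,2)^d$ has closure embedded in $\Omega$. Let $\mathcal V$ be the space of divergence-free fields in $C_c^\infty(\mathcal O)$.

Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and pairing, $A$ for the Stokes operator, and $(\nabla\varphi)_{ij}=\partial_j\varphi_i$. The embedding $V\subset L^4$ is compact. Put

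$$a_0(v,\varphi)=\int\nabla v:\nabla\varphi,\qquad \|v\|_V^2=a_0(v,v),\qquad \mathfrak t(v,\varphi)=\int v\otimes v:\nabla\varphi .$$

For a bounded field $\alpha(x)$ of linear maps from vectors to symmetric matrices, put

$$k_\alpha(v,\varphi)=\int\alpha v:\nabla\varphi .$$

For $U\in\mathcal V$, let $k_U$ be the case $\alpha v=U\otimes v+v\otimes U$. The linearization of (1) at $U$ is $(\partial_tv,\varphi)=-(a_0-k_U)(v,\varphi)$.

A **model** is a bounded real bilinear form $a$ on a closed subspace $E\subset V$ such that $a(v,v)\ge c\|v\|_V^2-C\|v\|^2$ for some $c>0$. Forms are extended complex-bilinearly. The generator $L$ of $a$ is defined by $(Lv,\varphi)=-a(v,\varphi)$ and acts in the $H$-closure of $E$. It has compact resolvent. Put

$$F=\{v\in E:a(v,\cdot)=0\},\qquad F^*=\{\varphi\in E:a(\cdot,\varphi)=0\}.$$

The model is **$n$-good** if:

- **(G1)** Zero is a semisimple eigenvalue of $L$, and all other eigenvalues have negative real part.
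- **(G2)** Every bilinear form on $F\times F^*$ is the restriction of some $k_W$ with $W\in\mathcal V$.
- **(G3)** There is an $n$-dimensional subspace $S\subset F$ on which the forms $\mathfrak t(\cdot,\varphi)$, $\varphi\in F^*$, give all quadratic forms.

By (G1), the $L^2$ pairing between $F$ and $F^*$ is nondegenerate.

**Theorem 3.** *For every $n$ there is $U\in\mathcal V$ such that $a_0-k_U$ is $n$-good on $V$.*

We prove this in Sections 4–6.

## 3. Unfolding: Theorem 3 implies Theorem 1

We use two standard facts.

**Persistence** ([F], [HPS, Theorem 4.1]). Consider a closed invariant $C^k$ submanifold of a finite-dimensional flow. Call it *$k$-normally attracting* if the linearized flow is $O(e^{-\lambda t})$ on the normal bundle for $t\ge0$ and $O(e^{\mu|t|})$ on the tangent bundle, with $\lambda>k\mu\geq0$. In that case every $C^k$-close vector field has a $C^k$-close, $k$-normally attracting invariant manifold, and this manifold has property 2.

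**Slow manifolds** ([He, §6.1], [CL]). Let $L$ generate an exponentially decaying analytic semigroup on a Hilbert space $Z$, and let $Z^s$, $0\le s<1$, be a fractional power space. Consider

$$\dot x=\varepsilon\Phi(x,y),\qquad \dot y=Ly+\varepsilon\Psi(x,y), \tag{2}$$

where $(\Phi,\Psi):\mathbb R^m\times Z^s\to\mathbb R^m\times Z$ has $C^{k+2}$ norm at most $b$. For $0<\varepsilon<\varepsilon_0$ there is an invariant graph $y=\sigma(x)$ with $\|\sigma\|_{C^k}\le C\varepsilon$. Every solution stays within $Ce^{-ct}\|y(0)-\sigma(x(0))\|_{Z^s}$ of a solution on the graph. The constants depend on $\Phi,\Psi$ only through $b$.

Call a finite-dimensional vector field **robust** if, for some $k\ge r+1$ and some closed ball, all fields $C^k$-close to it on that ball realize $X$ in the interior of the ball. The slow manifold theorem has the following consequence.

**(R)** *Let $\Phi,\Psi$ be continuous polynomial maps with $\Phi(\cdot,0)$ robust. For small $\varepsilon$, system (2) realizes $X$. This persists when $\Phi,\Psi$ are slightly perturbed in $C^{k+2}$ on a large ball.*

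To see this, cut off $\Phi,\Psi$ outside a large ball. The reduced field $\Phi(x,\sigma(x))$ is $C^k$-close to the original $\Phi(x,0)$, so it realizes $X$. The two tracking estimates combine to give property 2. They also show that nearby orbits never meet the cutoff.

**Step 1: there is a robust field of degree at most two.** Let $k=r+1$. Embed $M$ in some $\mathbb R^m$, extend $X$, and subtract a large multiple of $\nabla\operatorname{dist}(\cdot,M)^2$ near $M$. This makes $M$ $k$-normally attracting. By persistence, a close polynomial approximation $Y_1$, of some degree $D$, realizes $X$ on a $k$-normally attracting manifold $M_1$.

Let $\iota(x)=(x^\gamma)_{1\le|\gamma|\le D}\in\mathbb R^n$. The derivative of $x^\gamma$ along $Y_1$ has degree less than $2D$. It therefore equals $Q_\gamma(\iota(x))$ for a polynomial $Q_\gamma$ of degree at most two.

For $|\gamma|\ge2$, split $\gamma=\gamma'+\gamma''$ nontrivially and put $\rho_\gamma=y_\gamma-y_{\gamma'}y_{\gamma''}$. For $|\gamma|=1$, put $\rho_\gamma=0$. Define $Y$ by

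$$\dot y_\gamma=Q_\gamma(y)-\Lambda\rho_\gamma(y).$$

The set $\iota(\mathbb R^m)=\{\rho=0\}$ is invariant and carries the flow of $Y_1$. Along $\iota(M_1)$ the normal linearization is $\dot\rho=[-\Lambda(I+N)+O(1)]\rho$, where $N$ is bounded and strictly triangular with respect to degree. In a suitable weighted norm, $\|N\|\le\frac12$. For large $\Lambda$ the manifold $\iota(M_1)$ is therefore $k$-normally attracting, and $Y$ is robust.

**Step 2: the quadratic part can be taken from the fluid.** Put $l=2n+2$ and choose $U$ such that $a_0-k_U$ is $nl$-good. Define a quadratic map $q:F\to F$ by

$$(q(v),\varphi)=\mathfrak t(v,\varphi)\qquad(\varphi\in F^*).$$

By (G3), the associated linear map $\hat q:\operatorname{Sym}^2S\to F$ is injective. Hence $\dim\hat q^{-1}(S)\le nl$.

Identify $S$ with $\mathbb R^n\otimes\mathbb R^l$, and let $S_{ij}=\mathbb R^n\otimes(e_i+e_j)$ for $i<j$. The spaces $\operatorname{Sym}^2S_{ij}$ are in direct sum, as their off-diagonal blocks show. There are $l(l-1)/2>nl$ of them, so one meets $\hat q^{-1}(S)$ trivially. Call the corresponding space $S'$ and regard $Y$ as a field on $S'$. Write $Y=Y^{(2)}+Y^{(1)}+Y^{(0)}$ in homogeneous parts.

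Since $\hat q$ is injective and $\hat q(\operatorname{Sym}^2S')\cap S'=0$, there is a linear projection $\Pi:F\to S'$ with $\Pi q=Y^{(2)}$ on $S'$. Consider

$$\dot v=q(v)+Y^{(1)}\Pi v+Y^{(0)}-\Lambda'(v-\Pi v).$$

In the variables $x=\Pi v$, $y=v-\Pi v$ and the time $\Lambda't$, this is (2) with $\varepsilon=1/\Lambda'$ and $\Phi(\cdot,0)=Y$. By (R), it is robust for large $\Lambda'$. We have found $B\in\operatorname{End}F$ and $b_0\in F$ such that $q(v)+Bv+b_0$ is robust.

**Step 3: blow-up.** By (G2), choose $W\in\mathcal V$ with $k_W(v,\varphi)=(Bv,\varphi)$ on $F\times F^*$. Also by (G2), no nonzero $\varphi\in F^*$ has $\nabla\varphi=0$ on $\mathcal O$. So there is a field $f_0$, the divergence of a matrix field in $C_c^\infty(\mathcal O)$, with $(f_0,\varphi)=(b_0,\varphi)$ on $F^*$. Set

$$U_\varepsilon=U+\varepsilon W,\qquad f=-\Delta U_\varepsilon+(U_\varepsilon\cdot\nabla)U_\varepsilon+\varepsilon^2f_0,\qquad u=U_\varepsilon+\varepsilon v.$$

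Then $f\in C_c^\infty(\mathcal O)$ has zero mean, and (1) becomes exactly

$$(\partial_tv,\varphi)=-(a_0-k_U)(v,\varphi)+\varepsilon\big[\mathfrak t(v,\varphi)+k_W(v,\varphi)+(f_0,\varphi)\big].$$

Take $Z=D(A^{-1/4})$, so that $V=Z^{3/4}$. The bracket is a continuous polynomial map $V\to Z$, because $(v\cdot\nabla)v\in L^{3/2}$ and $D(A^{1/4})\subset L^3$. The linear part is a lower-order perturbation of $-A$ and generates an analytic semigroup. By (G1), this semigroup decays exponentially on the spectral complement of $F$.

The spectral splitting gives a system (2) with $\Phi(x,0)=q(x)+Bx+b_0$. By (R), it realizes $X$ for small $\varepsilon$. Small $L^2$ changes of $f_0$ are also covered by (R). This proves Theorem 1. ∎

## 4. Limits of models

Let $a_K$ on $E_K$ and $a$ on $E$ be models. Write $a_K\Rightarrow a$ if, for large $K$, there are linear isomorphisms $J_K$ of $E_K$ such that the forms $\tilde a_K(u,\varphi)=a_K(J_Ku,\varphi)$ satisfy:

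- **(L1)** $\|J_Ku-u\|\le o(1)\|u\|$ and $\|J_Ku-u\|_{L^4}\le o(1)\|u\|_V$, uniformly in $u$.
- **(L2)** $\operatorname{Re}\tilde a_K(u,\bar u)\ge c\|u\|_V^2-C\|u\|^2$ and $|\operatorname{Im}\tilde a_K(u,\bar u)|\le C\|u\|_V^2$, with $c,C>0$ independent of $K$.
- **(L3)** Suppose that, along a subsequence, $u_K\in E_K$, $u_K\rightharpoonup u$ in $V$, $g_K\to g$ in $V'$, and $\tilde a_K(u_K,\cdot)=g_K$ on $E_K$. Then $u\in E$ and $a(u,\cdot)=g$ on $E$.

We have $|k_W(v,\varphi)|\le C\|W\|_\infty\|v\|\|\varphi\|_V$. Hence

$$a_K\Rightarrow a\ \text{ and }\ W_K\to W\text{ uniformly}\quad\text{imply}\quad a_K-k_{W_K}\Rightarrow a-k_W. \tag{3}$$

**Lemma 4.** *If $a_K\Rightarrow a$ and $a$ is $n$-good, then for large $K$ there is $W_K\in\mathcal V$ such that $a_K-k_{W_K}$ is $n$-good.*

*Proof. Resolvents.* Fix a large real $\lambda$. Define $R_K:H\to E_K$ by

$$a_K(R_Kg,\varphi)+\lambda(R_Kg,\varphi)=(g,\varphi)\qquad(\varphi\in E_K),$$

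and define $R$ likewise. The nonzero eigenvalues of these operators are the numbers $(\lambda-z)^{-1}$, where $z$ is an eigenvalue of the generator.

By (L1) and (L2), the forms $\tilde a_K+\lambda(J_K\cdot,\cdot)$ are uniformly coercive. So $J_K^{-1}R_K$ and $R_K^*$ are uniformly bounded from $H$ to $V$. If $g_K\rightharpoonup g$ in $H$, then (L3) gives $J_K^{-1}R_Kg_K\rightharpoonup Rg$ in $V$, and (L1) gives $R_Kg_K\to Rg$ in $L^4$. Thus

$$\|R_K-R\|_{H\to L^4}\to0. \tag{4}$$

*Eigenvalues with $\operatorname{Re}z\ge0$ stay bounded.* Let $J_Ku$ be a corresponding eigenvector, with $\|u\|=1$. Then $\tilde a_K(u,\bar u)=-z(1+o(1))$. Therefore

$$\operatorname{Re}\tilde a_K(u,\bar u)\le o(1)\,|\operatorname{Im}\tilde a_K(u,\bar u)|.$$

Now (L2) bounds first $\|u\|_V$ and then $|z|$.

*Restoring the kernel.* Choose $L^2$-dual bases $v_i$ of $F$ and $\varphi_j$ of $F^*$, and let $N=\dim F$. By (G2), there is a linear map $c\mapsto W_c$ from $\mathbb R^{N\times N}$ to $\mathcal V$ with $k_{W_c}(v_i,\varphi_j)=c_{ji}$.

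Let $P^c$ and $P_K^c$ be the Riesz projections of the resolvents of $a-k_{W_c}$ and $a_K-k_{W_c}$, for a small circle around $1/\lambda$. For $|c|\le\rho$, with $\rho$ small and $K$ large, they have rank $N$. Let $G(c)$ and $G_K(c)$ be the real matrices of the generators on their ranges, in the bases $P^cv_i$ and $P_K^cv_i$. These matrices are continuous in $c$. By (3) and (4), $G_K\to G$ uniformly on $|c|\le\rho$.

Since $a(\cdot,\varphi_j)=0$,

$$-(a-k_{W_c})(P^cv_i,\varphi_j)=k_{W_c}(P^cv_i,\varphi_j)=c_{ji}+o(|c|).$$

So $G(c)=c+o(|c|)$. Shrink $\rho$ until $|G(c)-c|\le|c|/2$. For large $K$, the map $c\mapsto c-G_K(c)$ sends the ball $|c|\le\rho$ into itself. Brouwer's theorem gives $c_K$ with $G_K(c_K)=0$, and necessarily $c_K\to0$.

Replace $a_K$ by $a_K-k_{W_{c_K}}$, which still converges to $a$. Its eigenvalues with $\operatorname{Re}z\ge0$ are bounded, so by (4) and (G1) they tend to zero. For large $K$ they therefore belong to the cluster on which the generator is $G_K(c_K)=0$. This proves (G1).

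Write $P_K=P_K^{c_K}$. The kernel vectors $P_Kv_i=\lambda R_KP_Kv_i$ converge to $v_i$ in $L^4$. The cokernel vectors $P_K^*\varphi_j=\lambda R_K^*P_K^*\varphi_j$ converge to $\varphi_j$ weakly in $V$. So the coefficients of $\mathfrak t$ and of each $k_W$ in these bases converge. Conditions (G2) and (G3) are maximal-rank conditions on finitely many such coefficients, so they persist. ∎

Define the **attainable** models to be the smallest class that contains all $a_0-k_U$, $U\in\mathcal V$, and is closed under $\Rightarrow$.

**It suffices to find one attainable $n$-good model.** Indeed, consider the class of models $a$ such that no $a-k_W$ is $n$-good. By (3) and Lemma 4, this class is closed under $\Rightarrow$. If Theorem 3 failed, it would contain every $a_0-k_U$, and hence every attainable model.

## 5. Attainable models

### 5.1 Stresses linear in the velocity

For $\zeta\in\mathbb R^d\setminus\{0\}$ and $c\in C_c^\infty(\mathcal O;\mathbb C^d)$ with $c\cdot\zeta=0$, put

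$$\mathcal W_K[ce^{i\zeta\cdot y}]=e^{iK\zeta\cdot x}\Big(c+\frac{(\zeta\cdot\nabla)c-\zeta\operatorname{div}c}{iK|\zeta|^2}\Big), \tag{5}$$

and extend linearly. This field is the divergence of the antisymmetric matrix $(c\otimes\zeta-\zeta\otimes c)e^{iK\zeta\cdot x}/(iK|\zeta|^2)$, so it is divergence-free.

For trigonometric polynomials in $y$, with arbitrary real frequencies, let $\langle\cdot\rangle$ denote the mean. On matrix-valued ones, define $\mathcal G$ to be zero on constants and

$$\mathcal G(\sigma e^{i\zeta\cdot y})=-i|\zeta|^{-2}P_\zeta(\sigma\zeta)\,e^{i\zeta\cdot y},$$

where $P_\zeta$ is the orthogonal projection onto $\zeta^\perp$.

Let $\beta(x,y)$ be a real trigonometric polynomial in $y$ with coefficients in $C_c^\infty(\mathcal O)$. Its values are linear maps from vectors to symmetric matrices. For $u\in\mathbb R^d$, put

$$\sigma_1=\beta u,\qquad \sigma_{j+1}=\beta\,\mathcal G\sigma_j.$$

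**Lemma 5.** *Let $\ell\in\{2,3\}$, and suppose that $\langle\sigma_j\rangle=0$ for $j<\ell$. Define $\beta_{\rm eff}u=\langle\sigma_\ell\rangle$ and $\beta_K(x)=K^{1-1/\ell}\beta(x,Kx)$. If $\alpha_K\to\alpha$ uniformly, then on $V$*

$$a_0-k_{\alpha_K+\beta_K}\Rightarrow a_0-k_{\alpha+\beta_{\rm eff}}.$$

*Proof.* Put $\epsilon=K^{-1/\ell}$ and $\kappa=K\epsilon^{1/2}$. Let $P$ be the spectral projection of $A$ for $[0,\kappa^2]$. Elliptic regularity gives

$$\|Pu\|_{H^m}\le C_m\kappa^m\|u\|,\qquad \|Pu\|_{H^{m+1}}\le C_m\kappa^m\|u\|_V,\qquad \|u-Pu\|\le\kappa^{-1}\|u\|_V.$$

For $u\in V$, form $\sigma_j$ with the vector $(Pu)(x)$, and set

$$w_j=\epsilon^j\,\mathcal W_K[\mathcal G\sigma_j],\qquad w=w_1+\dots+w_\ell,\qquad J_Ku=u+(I-P)w.$$

Since $(J_K-I)^2=0$, the map $J_K$ is invertible.

Pair $w$ with an element of $PV$ and integrate by parts against the phases. Each integration gains a factor $\kappa/K=\epsilon^{1/2}$. Hence $\|Pw\|_V\le C_mK^{-m}\|u\|$ for every $m$, and $Pw$ is negligible below. By (5), $\|w\|\le C\epsilon\|u\|$ and $\|w\|_{L^4}\le C\epsilon\|u\|_V$. This proves (L1).

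Let $\|u\|_V=\|\varphi\|_V=1$, and evaluate all functions of $y$ at $y=Kx$. We claim that

$$\epsilon^jK\int(\sigma_j-\langle\sigma_j\rangle):\nabla\varphi=a_0(w_j,\varphi)+O(\epsilon^j). \tag{6}$$

Consider one nonconstant mode $\sigma e^{i\zeta\cdot y}$ of $\sigma_j$, and let $ce^{i\zeta\cdot y}$ be its image under $\mathcal G$. We have $\|\sigma\|_{H^1}\le C$ and $\|\sigma\|_{H^2}\le CK$. Thus

$$\nabla\mathcal W_K[ce^{i\zeta\cdot y}]=iK\,c\otimes\zeta\,e^{iK\zeta\cdot x}+O_{L^2}(1).$$

The matrix $\varrho=\sigma-ic\otimes\zeta-|\zeta|^{-2}(\zeta\cdot\sigma\zeta)I$ satisfies $\varrho\zeta=0$. By (5), each row of $K\varrho e^{iK\zeta\cdot x}$ is within $O_{L^2}(1)$ of a compactly supported divergence-free field. Matrices with such rows pair to zero with $\nabla\varphi$, and so do scalar multiples of $I$. This proves (6).

Next, $k_{\beta_K}(Pu,\varphi)=\epsilon K\int\sigma_1:\nabla\varphi$, and (5) gives

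$$k_{\beta_K}(w_j,\varphi)=\epsilon^{j+1}K\int\sigma_{j+1}:\nabla\varphi+O(\epsilon^{j+1}).$$

Also $k_{\beta_K}(u-Pu,\varphi)=O(\epsilon K/\kappa)=O(\epsilon^{1/2})$. Add these identities and use (6). Since $\epsilon^\ell K=1$, the term containing $\sigma_{\ell+1}$ is $O(\epsilon)$. We obtain

$$k_{\beta_K}(u+w,\varphi)=a_0(w,\varphi)+k_{\beta_{\rm eff}}(u,\varphi)+O(\epsilon^{1/2}).$$

Finally, $k_{\alpha_K}(J_Ku,\varphi)=k_\alpha(u,\varphi)+o(1)$. So $\tilde a_K\to a_0-k_{\alpha+\beta_{\rm eff}}$ in the norm of bilinear forms on $V$. This implies (L2) and (L3). ∎

*Superposition.* Suppose finitely many $\beta^{(i)}$ satisfy the hypothesis with the same $\ell$. Consider $\sum_i\beta^{(i)}(x,\theta_iy)$ with generic $\theta_i>0$. A sum of at most three frequencies can vanish only if all come from the same summand, because otherwise some summand contributes exactly one frequency. So the hypothesis holds for the sum, with effective tensor $\sum_i\theta_i^{1-\ell}\beta^{(i)}_{\rm eff}$.

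Write $v_\tau=v\cdot\tau$. Let $\mathcal A$ be the space of finite sums of the fields

$$\alpha v=b(x)\,v_\tau\,\tau\otimes\tau,\qquad \alpha v=b(x)\,v_\tau\,(\tau\otimes\tau'+\tau'\otimes\tau),$$

where $b\in C_c^\infty(\mathcal O)$ and $\tau,\tau'$ are constant orthonormal vectors.

**Lemma 6.** *The model $a_0-k_\alpha$ is attainable for every $\alpha\in\mathcal A$.*

*Proof.* Let $e_1,e_2$ be any orthonormal pair. Let $\perp$ denote rotation by $\pi/2$ in their plane, and put $O=e_1\otimes e_2+e_2\otimes e_1$. In this plane take

$$\zeta_1=(s,1),\qquad\zeta_2=(-s,1),\qquad\zeta_3=(0,-2),\qquad s\in\{1,2\}.$$

Let $W=2\sum_jb_j(x)\zeta_j^\perp\cos(\zeta_j\cdot y)$ and $\beta u=W\otimes u+u\otimes W$. Put $n_j=|\zeta_j|^2$ and $r_j=u\cdot\zeta_j/n_j$. Then

$$\mathcal G\sigma_1=2\sum_jr_jb_j\zeta_j^\perp\sin(\zeta_j\cdot y),$$

so $\langle\sigma_1\rangle=\langle\sigma_2\rangle=0$.

At the frequency $\zeta_1+\zeta_2=-\zeta_3$, the coefficient of $\sigma_2$ is

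$$-i(r_1+r_2)b_1b_2\,(\zeta_1^\perp\otimes\zeta_2^\perp+\zeta_2^\perp\otimes\zeta_1^\perp).$$

Since $\zeta_1^\perp\cdot\zeta_2=2s$, the corresponding coefficient of $\mathcal G\sigma_2$ is $2s(r_1+r_2)b_1b_2(n_2-n_1)n_3^{-2}\zeta_3^\perp$. Summing over cyclic permutations and conjugates gives

$$\langle\sigma_3\rangle=8s\,b_1b_2b_3\sum_{\rm cyc}\frac{(n_2-n_1)(r_1+r_2)}{n_3^2}\,\zeta_3^\perp\otimes\zeta_3^\perp=\frac{8s^2(s^2-3)}{(1+s^2)^3}\,b_1b_2b_3\,T_su,$$

where

$$T_su=2u_1(e_1\otimes e_1+s^2e_2\otimes e_2)+(1-s^2)u_2O.$$

The field $U_K=K^{2/3}\mathcal W_K[W]\in\mathcal V$ differs from $K^{2/3}W(x,Kx)$ by $O(K^{-1/3})$ uniformly. The product $b_1b_2b_3$ can be any function in $C_c^\infty(\mathcal O)$. Apply Lemma 5 with $\ell=3$ and use superposition. It follows that $a_0-k_\alpha$ is attainable whenever $\alpha$ is a finite sum of fields $b(x)T_0$, for various orthonormal pairs, where

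$$T_0u=\tfrac13(4T_1-T_2)u=2u_1e_1\otimes e_1+u_2O.$$

Let $T_0'$ be $T_0$ with $e_1,e_2$ exchanged, and now take $\beta=b_1\cos y_2\,T_0+b_2\sin y_2\,T_0'$. Then $\mathcal G\sigma_1=(b_1u_2\sin y_2-b_2u_1\cos y_2)e_1$, and

$$\langle\sigma_2\rangle=\tfrac12b_1b_2\,(u_2O-2u_1e_1\otimes e_1).$$

The fields $\beta_K$ belong to the class just obtained. Lemma 5 with $\ell=2$, and superposition, therefore allow us to add these tensors as well. Together with $T_0$, they span $u_1e_1\otimes e_1$ and $u_2O$. ∎

### 5.2 Inextensible fibres

**Lemma 7.** *Let $\tau_1,\dots,\tau_m$ be unit vectors, $\gamma_i\in C_c^\infty(\mathcal O)$, and $\alpha\in\mathcal A$. Then the following model on $V$ is attainable:*

$$a_0(v,\varphi)+\sum_i\int\gamma_i^2\,\partial_{\tau_i}v_{\tau_i}\,\partial_{\tau_i}\varphi_{\tau_i}-k_\alpha(v,\varphi).$$

*Proof.* We use induction on $m$, starting from Lemma 6, and Tartar's method of oscillating test functions. Write the second-order part already obtained as $a'(v,\varphi)=\int\mathsf C_x(\nabla v,\nabla\varphi)$, with $\mathsf C_x$ symmetric and positive definite. We add one pair $(\tau,\gamma)$.

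Choose a unit vector $\xi\perp\tau$. Define a smooth field $w(x)\in\xi^\perp$ by

$$\mathsf C_x(s\otimes\xi,w\otimes\xi)=s_\tau\qquad(s\in\xi^\perp).$$

Taking $s=w$ shows that $w_\tau>0$. Put $b=\gamma\sqrt{2/w_\tau}$ and $\vartheta=K\xi\cdot x$. By induction,

$$a_K(v,\varphi)=(a'-k_\alpha)(v,\varphi)-K\int b\cos\vartheta\;v_\tau\,\partial_\tau\varphi_\tau$$

is attainable. Take $J_K=I$. Integration by parts gives

$$\begin{aligned}K\int b\cos\vartheta\;v_\tau\partial_\tau\varphi_\tau={}&\int b\sin\vartheta\,(\partial_\tau v_\tau\,\partial_\xi\varphi_\tau-\partial_\xi v_\tau\,\partial_\tau\varphi_\tau)\\&+\int\sin\vartheta\;v_\tau(\partial_\tau b\,\partial_\xi\varphi_\tau-\partial_\xi b\,\partial_\tau\varphi_\tau).\end{aligned}\tag{7}$$

The first term is antisymmetric and uniformly bounded. The second is $O(\|v\|\|\varphi\|_V)$. Hence (L2) holds.

Let $u_K,g_K$ be as in (L3). Along a subsequence, $\sin\vartheta\,\nabla u_K$ converges weakly in $L^2$. Derivatives orthogonal to $\xi$ commute with $\sin\vartheta$, and $\sin\vartheta\,u_K\rightharpoonup0$. So the limit has the form $s\otimes\xi$, and incompressibility gives $s\perp\xi$. For fixed $\varphi$, (7) yields

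$$(a'-k_\alpha)(u,\varphi)+\int b\,s_\tau\,\partial_\tau\varphi_\tau=g(\varphi). \tag{8}$$

For $\eta\in C_c^\infty(\mathcal O)$, test with $\varphi_K=K^{-1}\operatorname{Re}\mathcal W_K[\eta we^{i\xi\cdot y}]$. These fields tend weakly to zero in $V$, and uniformly

$$\nabla\varphi_K=-\eta\sin\vartheta\;w\otimes\xi+O(K^{-1}),\qquad K\partial_\tau(\varphi_K)_\tau=\partial_\tau(\eta w_\tau)\cos\vartheta+O(K^{-1}).$$

In the limit,

$$-\int\eta s_\tau-\tfrac12\int bu_\tau\,\partial_\tau(\eta w_\tau)=0.$$

Thus $s_\tau=\frac12w_\tau\partial_\tau(bu_\tau)$ on $\mathcal O$. The integral in (8) is therefore

$$\int\gamma^2\partial_\tau u_\tau\,\partial_\tau\varphi_\tau+\tfrac12\int bw_\tau(\partial_\tau b)\,u_\tau\,\partial_\tau\varphi_\tau.$$

The last term is $k_{\alpha'}(u,\varphi)$ for some $\alpha'\in\mathcal A$ independent of $\alpha$. Replacing $\alpha$ by $\alpha+\alpha'$ completes the induction. ∎

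If $d=2$, let $Q=\{x_1>0,\ x_2>0,\ x_1+x_2<1\}$. If $d=3$, let $Q$ be this triangle times $(-\frac12,\frac12)$. From now on,

$$E=\{v\in V:\ \partial_iv_j+\partial_jv_i=0\text{ on }Q\text{ whenever }\{i,j\}\ne\{1,2\}\}.$$

Equivalently, $\partial_\tau v_\tau=0$ on $Q$ for $\tau=e_1,e_2$ and, if $d=3$, also for $\tau=e_3$, $(e_1+e_3)/\sqrt2$, $(e_2+e_3)/\sqrt2$.

**Lemma 8.** *For $\alpha\in\mathcal A$, the restriction of $a_0-k_\alpha$ to $E$ is attainable.*

*Proof.* Choose $\gamma\in C_c^\infty(\mathcal O)$ that is nonzero exactly on $Q$. Apply Lemma 7 with the directions just listed and $\gamma_i=K\gamma$. Take $J_K=I$. The added form is symmetric and nonnegative, so (L2) holds.

In (L3), testing with $u_K$ gives $\|\gamma\,\partial_\tau(u_K)_\tau\|=O(K^{-1})$ for each listed direction. So $u\in E$. The added form vanishes on test functions in $E$, which gives the limit equation. ∎

### 5.3 Nonlocal couplings

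On $Q$, every $v\in E$ has the form

$$\begin{aligned}v_1&=G_1(x_2)-x_3(c_1+c_3x_2),\\ v_2&=G_2(x_1)-x_3(c_2+c_3x_1),\\ v_3&=c_0+c_1x_1+c_2x_2+c_3x_1x_2.\end{aligned}\tag{9}$$

Indeed, $\partial_3v_3=0$ and $\partial_i^2v_3=-\partial_3\partial_iv_i=0$ for $i=1,2$, which gives $v_3$. The relations $\partial_3v_i=-\partial_iv_3$ and $\partial_iv_i=0$ then give $v_1$ and $v_2$. If $d=2$, omit $v_3$ and everything involving $x_3$, here and below.

Any two profiles $G_1,G_2\in C^\infty[0,1]$ occur. To see this, cut off a stream function outside $\overline Q$ and apply $\nabla^\perp=(-\partial_2,\partial_1,0)$.

Let $\mathcal D=\{\eta'':\eta\in C_c^\infty(0,1)\}$. For $h\in\mathcal D$, define the **elementary functionals**

$$p_h(v)=\int_0^1hG_1,\qquad q_h(v)=\int_0^1hG_2.$$

Fix $\omega\in C_c^\infty(-\frac12,\frac12)$ with integral one. Since $h$ annihilates affine functions, $p_h(v)=\int v_1\,\chi(x_1)h(x_2)\omega(x_3)$ for any bump $\chi$ of integral one supported just to the right of $0$. So $p_h$, and likewise $q_h$, is bounded in the $L^2$ norm on $E$. Write $(p\otimes q)(v,\varphi)=p(v)q(\varphi)$.

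**Lemma 9.** *If $k$ is a finite linear combination of products of two elementary functionals, then $a_0+k$ is attainable on $E$.*

*Proof.* Call a linear space $\mathcal K$ of such forms *admissible* if $a_0+k$ is attainable for all $k\in\mathcal K$.

Let $h,\tilde h\in\mathcal D$ satisfy $\max\operatorname{supp}h+\max\operatorname{supp}\tilde h<1$. Write $\tilde h=\eta''$, and take

$$\alpha v=\eta'(x_1)h(x_2)\omega(x_3)\,v_1\,(e_1\otimes e_2+e_2\otimes e_1).$$

This field belongs to $\mathcal A$ and is supported in $Q$. On $Q$, the product $v_1\partial_2\varphi_1$ is independent of $x_1$, and $\int\eta'=0$. Hence (9) gives

$$k_\alpha(v,\varphi)=\int\eta'h\,\omega\;v_1\,\partial_1\varphi_2=-p_h(v)\,q_{\tilde h}(\varphi).$$

Exchanging the coordinates gives $q_{\tilde h}\otimes p_h$ in the same way. By Lemma 8, the span $\mathcal K_0$ of all these products is admissible.

*Relay claim.* Let $\mathcal K$ be admissible and let $p,q$ be elementary. Suppose that $p\otimes m$ and $m\otimes q$ lie in $\mathcal K$ for all $m$ in an infinite-dimensional space of elementary functionals. Then $\mathcal K+\mathbb R\,p\otimes q$ is admissible.

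To prove this, choose $m_K$ in that space whose Riesz representatives $\hat m_K$ in $(E,a_0)$ are orthonormal. Then $\hat m_K\rightharpoonup0$. For $k\in\mathcal K$ and $t\in\mathbb R$, the models

$$a_K=a_0+k+t\,p\otimes m_K+m_K\otimes q$$

are attainable. They satisfy (L2) with $J_K=I$, because $k,p,q$ are $L^2$-bounded. In (L3), testing with $\hat m_K$ gives $m_K(u_K)\to-t\,p(u)$. Testing with a fixed $\varphi$ then shows that $a_K\Rightarrow a_0+k-t\,p\otimes q$. The claim follows.

Starting from $\mathcal K_0$, we can now add any $p_h\otimes p_{\tilde h}$, using relays $q_g$ with $g$ supported near $0$. Likewise we can add any $q_h\otimes q_{\tilde h}$. Each form involves only finitely many products, so the span of $\mathcal K_0$ and all these products is admissible. Finally, relays $p_g$ with $g$ supported near $0$ give every $p_h\otimes q_{\tilde h}$ and every $q_h\otimes p_{\tilde h}$. ∎

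## 6. An attainable good model

Give $E$ the inner product $a_0$. Let $\Sigma$ be the span of the Riesz representatives of the elementary functionals. Put $E_1=\overline\Sigma$ and $E_0=E_1^\perp$, with orthogonal projections $\Pi_1,\Pi_0$. The space $E_0$ consists of the fields whose two profiles are affine. On $Q$, these fields are polynomials of degree at most two.

Let $F\subset\Sigma$ be a nonzero finite-dimensional subspace, with orthogonal projection $\Pi_F$. Define on $E$

$$a_F(v,\varphi)=a_0(v,\varphi)-a_0(\Pi_Fv,\Pi_F\varphi).$$

By Lemma 9, $a_F$ is attainable. It is symmetric and nonnegative with kernel $F$. So (G1) holds, and $F^*=F$. It remains to choose $F$ so that (G2) and (G3) hold.

**Lemma 10.** *Let $\mathcal I=\{(i,k):1\le i\le k\le n\}$. There are $v^1,\dots,v^n\in E_1$ and $\psi^j\in E_1$, $j\in\mathcal I$, such that the functions $\xi\mapsto\mathfrak t(\sum_l\xi_lv^l,\psi^j)$ form a basis of the quadratic forms on $\mathbb R^n$.*

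*Proof.* Take $|\mathcal I|+2$ nonzero functions $\chi_j\in C_c^\infty(0,1)$ with disjoint supports. For $w\in E$ with profiles $G_1,G_2$, put

$$m_j(w)=\frac12\int_Q\chi_j(x_2)^2w_2=\frac12\int_0^1G_2(x_1)\Big(\int_0^{1-x_1}\chi_j^2\Big)dx_1.$$

These functionals are independent on $E$, and their restrictions to $E_0$ have rank at most two. So $|\mathcal I|$ of them are independent on $E_1$. Label these by $\mathcal I$, and choose $w^1,\dots,w^n\in E_1$ with

$$m_{(i,k)}(w^l)=\delta_{il}.$$

Let $\eta_K$ be a cutoff equal to one on $Q$, supported within distance $1/K$ of $Q$, with $|\nabla^m\eta_K|\le C_mK^m$. Define fields in $E$ by

$$u^j=-K^{-3/2}\nabla^\perp\big(\eta_K\chi_j(x_2)\sin Kx_2\big),\qquad \varphi^j=K^{-3/2}\nabla^\perp\big(\eta_K\chi_j(x_2)\cos Kx_2\big).$$

They are uniformly $O(K^{-1/2})$. On $Q$ they are parallel to $e_1$ and depend only on $x_2$, with

$$u_1^j=K^{-1/2}\chi_j\cos Kx_2+O(K^{-3/2}),\qquad \partial_2\varphi^j_1=K^{1/2}\chi_j\cos Kx_2+O(K^{-1/2}).$$

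Outside $Q$, their gradients are $O(K^{1/2})$ and supported on a set of measure $O(K^{-1})$. These gradients are therefore bounded and weakly null in $L^2(\Omega\setminus Q)$.

Let $e\in E_0$. On $Q$ it is a polynomial of degree at most two with coefficients $O(\|e\|_V)$. Integrating over the sections $x_2=\text{const}$ and then by parts in $x_2$ gives

$$\int_Q\nabla u^j:\nabla e=O(K^{-1/2}\|e\|_V),$$

and the same holds for $\varphi^j$. Consequently $\Pi_0u^j$ and $\Pi_0\varphi^j$ are bounded and weakly null in $V$.

Fix $\xi\in\mathbb R^n$. Put

$$w=\sum_l\xi_lw^l,\qquad u=\sum_{(i,k)\in\mathcal I}\xi_ku^{(i,k)},\qquad v=w+\Pi_1u.$$

The field $v\in E_1$ is linear in $\xi$. Write $v=\tilde w+u$ with $\tilde w=w-\Pi_0u$. Then $\tilde w\rightharpoonup w$ in $V$ and $v\to w$ in $L^4$. Hence $\mathfrak t(v,\Pi_0\varphi^j)\to0$.

Now expand $\mathfrak t(\tilde w+u,\varphi^j)$. The term without $u$ equals $-\int(\tilde w\cdot\nabla\tilde w)\cdot\varphi^j=O(K^{-1/2})$. Outside $Q$, the terms containing $u$ are also $O(K^{-1/2})$. Inside $Q$, the only nonzero entry of $\nabla\varphi^j$ is $\partial_2\varphi_1^j$, and $u_2=0$. For $j=(i,k)$ we conclude that

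$$\mathfrak t(v,\Pi_1\varphi^j)=\xi_k\int_Q\tilde w_2\,\chi_j^2\cos^2Kx_2+o(1)\ \longrightarrow\ \xi_k\,m_j(w)=\xi_i\xi_k.$$

The limits form a basis of the quadratic forms. Take $K$ large, let $v^l$ be the coefficient of $\xi_l$ in $v$, and put $\psi^j=\Pi_1\varphi^j$. ∎

**Lemma 11.** *For every $N$, there is a dense set of tuples $(z^1,\dots,z^N)\in\Sigma^N$ that are linearly independent and whose span $F$ makes $a_F$ satisfy (G2).*

*Proof.* Choose nonzero $h_1,\dots,h_N\in\mathcal D$ with disjoint supports in $(0,\frac12)$. Put

$$\Psi_{ij}=h_i(x_1)h_j(x_2)\omega(x_3),\qquad W^{ij}=\nabla^\perp\Psi_{ij}\in\mathcal V.$$

For $v,\varphi\in E$, integration by parts and (9) give

$$\begin{aligned}k_{W^{ij}}(v,\varphi)&=\int(v_1\partial_1\Psi_{ij}-v_2\partial_2\Psi_{ij})(\partial_2\varphi_1+\partial_1\varphi_2)\\&=q_{h_i}(v)\,p_{h_j''}(\varphi)-p_{h_j}(v)\,q_{h_i''}(\varphi).\end{aligned}$$

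Consider the $N^2\times N^2$ matrix with entries $k_{W^{ij}}(z^k,z^l)$. Its determinant is a polynomial on $\Sigma^N$.

The $2N$ functions $h_i,h_i''$ are linearly independent, because $h''=ch$ has no nonzero compactly supported solution. So the functionals $q_{h_i},p_{h_i},p_{h_i''}$ are independent, and we can choose $z^k\in\Sigma$ with

$$q_{h_i}(z^k)=p_{h_i''}(z^k)=\delta_{ik},\qquad p_{h_i}(z^k)=0.$$

For this tuple the matrix is the identity. The determinant is therefore nonzero on a dense set. Wherever it is nonzero, the $z^k$ are independent and the forms $k_{W^{ij}}$ span all bilinear forms on $F\times F$. ∎

**Proof of Theorem 3.** Take the $N=n+|\mathcal I|$ vectors given by Lemma 10. The conclusion of that lemma is open in the $V$ norm, and $\Sigma$ is dense in $E_1$. We may therefore replace these vectors by a nearby tuple from Lemma 11. For its span $F$, the attainable model $a_F$ satisfies (G1), (G2) and (G3). By the last paragraph of Section 4, some $a_0-k_U$ with $U\in\mathcal V$ is $n$-good. ∎
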